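\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{claim}[equation]{Claim}
\newtheorem{fact}[equation]{Fact}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\SPSP}{\Sigma^{[k]}\Pi^{[d]}\Sigma\Pi^{[\delta]}}

\title{A Helly type theorem for logarithmic forms, and identity testing\\ for depth-4 circuits of unbounded bottom degree}
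\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides, over any field of characteristic zero, whether a sum of $k$ products of polynomials is zero. When the factors are given by their dense lists of coefficients, of total length $s$, it runs in time $s^{O(k^2)}$. Nothing is assumed about the degrees of the factors or the number of variables. In particular, $\SPSP$ circuits in $n$ variables can be tested in time $\big(kd\binom{n+\delta}{\delta}\big)^{O(k^2)}$, with an exponent that does not depend on $\delta$. The polynomial time algorithms that have come out of Sylvester-Gallai type theorems need $\delta$ to be a constant, and in addition $k\le 3$ or $\delta\le 2$. Unlike them, our algorithm is white-box.

The main step is a structure theorem for the linear relations among the forms $\dlog f_{a_1}\wedge\dots\wedge \dlog f_{a_K}$. A minimal relation may involve arbitrarily many polynomials. We show that every relation nevertheless has a certificate made of low degree forms, each with poles along at most $K+1$ of the polynomials. The proof uses the weight and Hodge filtrations, while the algorithm only has to solve linear equations.
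\end{abstract}

\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

The polynomial identity testing problem (PIT) asks for a deterministic algorithm that decides whether an arithmetic circuit computes zero. Circuits of depth $4$ already capture much of its difficulty \cite{AV08}. Here we consider those with a bounded number of multiplication gates below the output gate, that is, expressions
\begin{equation}\label{eq:circuit}
\Phi=T_1+\dots+T_k,\qquad T_i=\prod_{j}f_{i,j},\qquad f_{i,j}\in\F[x_1,\dots,x_n].
\end{equation}
If each $T_i$ has at most $d$ factors, all of degree at most $\delta$, then $\Phi$ is called a $\SPSP$ circuit. We begin with the approach to these circuits through Sylvester-Gallai type theorems, and then explain why it loses its force when $\delta$ grows.

\paragraph{Sylvester-Gallai type theorems and PIT:}
For $\delta=1$, Dvir and Shpilka \cite{DS07} showed that the factors of a simple and minimal identity span a space of small dimension. (Simple means that the $T_i$ have no common factor, and minimal that no proper subsum vanishes.) Kayal and Saxena \cite{KS07} gave a polynomial time white-box algorithm for every constant $k$. Black-box algorithms followed, first from Sylvester-Gallai type theorems \cite{KS09,SS13} and then over all fields \cite{SS12}.

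Beecken, Mittmann and Saxena \cite{BMS13} and Gupta \cite{Gup14} proposed to handle $\delta>1$ in the same way, by bounding the algebraic rank of the factors of an identity. Shpilka \cite{Shp20} proved a Sylvester-Gallai theorem for quadratic polynomials. Peleg and Shpilka proved the version in which a product of quadratics vanishes on the common zeros of two others \cite{PS20}, and then its colored version, which gave a polynomial time algorithm for $k=3$ and $\delta=2$ \cite{PS21}. Oliveira and Sengupta \cite{OS24} extended Shpilka's theorem to all degrees. The strongest algorithms obtained along these lines are the following.
\begin{itemize}
\item Garg, Oliveira and Sengupta \cite{GOS25} handle $k=3$ and every constant $\delta$. Guo and Wang \cite{GW25} found another approach to this case, when one of the gates is squarefree.
\item Garg, Oliveira, Sengupta, Shalmon and Shpilka \cite{GOSSS26} handle $\delta=2$ and every constant $k$.
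\end{itemize}
For general constants $k$ and $\delta$, the best published algorithm that we know of is the quasi-polynomial one of Dutta, Dwivedi and Saxena \cite{DDS21}. A recent overview can be found in \cite[Section~1.2]{KST26}.

\paragraph{Growing bottom degree:}
The circuits produced by depth reduction do not have constant $\delta$. Their bottom polynomials have growing degree and are written out monomial by monomial, at a cost of up to $\binom{n+\delta}{\delta}$ each. This suggests the following question.

\begin{problem}\label{prob:main}
Fix $k$. Can $\SPSP$ circuits be tested deterministically in time polynomial in $d$ and $\binom{n+\delta}{\delta}$, with an exponent that is independent of $\delta$?
\end{problem}

Better rank bounds would not settle it. The $2\delta+1$ irreducible factors of the identity
\begin{equation}\label{eq:long}
x_1\cdots x_\delta\;+\;y_1\cdots y_\delta\;-\;h=0,\qquad h:=x_1\cdots x_\delta+y_1\cdots y_\delta,
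\end{equation}
have algebraic rank $2\delta$. Hence any rank bound $R$ is at least $2\delta$, already for $k=3$. The algorithm derived from such a bound interpolates a polynomial in about $R$ variables, and this costs $d^{\Omega(\delta)}$ when $d$ is large.

\subsection{Our Result}

We answer Problem~\ref{prob:main} positively. Throughout, $\F$ is a field of characteristic zero, and time counts field operations and bit operations. Over $\Q$ all our bounds hold for bit complexity as well, up to a factor polynomial in the bit length of the coefficients.

A \emph{dense encoding} of a polynomial names $v$ variables and a degree bound $\delta$, and lists all $\binom{v+\delta}{\delta}$ coefficients. Different polynomials in the input may use different variables and different degree bounds.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given dense encodings of the $f_{i,j}$ of total length $s$, decides whether \eqref{eq:circuit} is zero in time $s^{O(k^2)}$. In particular, for all $k,d,\delta$ and $n$, it tests $\SPSP$ circuits in $n$ variables in time
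\[
\left(kd\binom{n+\delta}{\delta}\right)^{O(k^2)}.
\]
The constants in the exponents are absolute.
\end{theorem}

For instance, fix $k$ and consider ordinary depth-$4$ circuits of size $s$. The theorem gives polynomial time when every factor has degree $O(\log s)$ and involves $O(\log s)$ variables. It does so as well when every factor has degree $O(\log s/\log\log s)$ and involves $(\log s)^{O(1)}$ variables. We know of no earlier polynomial time algorithm in these ranges, even for $k=3$.

Theorem~\ref{thm:main} is a special case of a statement about all depth-$4$ circuits. It also allows any number of gates, combined in any way, as long as their algebraic rank is bounded. The \emph{size} of a list of products is the number of symbols used when every occurrence of every factor is written as a sum of monomials, with exponents in unary. Let $\Lambda_t$ be the largest number of integer points in a coordinate projection of a Minkowski sum of at most $t$ Newton polytopes of the factors (Definition~\ref{def:Lambda}).

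\begin{theorem}\label{thm:general}
There is a deterministic algorithm with the following property. Its input is a list of products of polynomials $T_1,\dots,T_m$, of size $s$ and of algebraic rank at most $k$. In time $\big(s^{k^2}\Lambda_{k(k+1)}\big)^{O(1)}$ it assigns integers from $\{0,\dots,2s\}$ to all but at most $k$ of the variables. For every polynomial $C$, if $C(T_1,\dots,T_m)$ is nonzero, then it remains nonzero under this assignment.
\end{theorem}

Both theorems rest on a description of the relations among logarithmic forms. Let $f_1,\dots,f_N\in\F[x_1,\dots,x_n]$ be nonzero, and write $\dlog f=df/f$. For $J=\{a_1<\dots<a_j\}\subseteq[N]$ put
\[
f_J=f_{a_1}\cdots f_{a_j},\qquad \omega_J=\dlog f_{a_1}\wedge\dots\wedge\dlog f_{a_j},
\]
and let $P_J$ be the Newton polytope of $f_J$. Thus $f_\emptyset=1$ and $P_\emptyset=\{0\}$. For $B\subseteq[n]$ let $\theta_B$ be the wedge product of the forms $\dlog x_i$, $i\in B$. We call a $p$-form \emph{$J$-bounded} if it is a linear combination of the forms
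\begin{equation}\label{eq:bounded}
\frac{\vx^u}{f_J^{\,p+1}}\;\theta_B,\qquad u\in (p+1)P_J\cap\Z^n,\quad |B|=p .
\end{equation}
Finally, let $\varepsilon(a,A)=(-1)^{|\{b\in A\,:\,b<a\}|}$.

\begin{theorem}\label{thm:structure-intro}
Let $K\ge1$, and let $c_I\in\F$ be given for all $I\subseteq[N]$ of size $K$. Then $\sum_I c_I\omega_I=0$ if and only if the following holds. For all pairs of disjoint sets $J,A\subseteq[N]$ with $|J|+|A|\le K+1$ there are $J$-bounded forms $w_{J,A}$, of degree $K-1+|A|$, such that every such pair satisfies
\begin{equation}\label{eq:system}
\begin{split}
(-1)^{|A|}\,dw_{J,A}&+\sum_{a\in J}\varepsilon(a,A)\,w_{J\setminus a,\,A\cup a}-\sum_{a\notin J\cup A}\varepsilon(a,A)\,w_{J,\,A\cup a}\\
&=\begin{cases}c_J\omega_J&\text{if $A=\emptyset$ and $|J|=K$,}\\0&\text{otherwise.}\end{cases}
\end{split}
\end{equation}
Here $w_{J,A}$ is read as $0$ when $|J|+|A|>K+1$.
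\end{theorem}

Checking $\sum_Ic_I\omega_I=0$ directly would require the common denominator $f_1\cdots f_N$, which is too large to expand. Each equation in \eqref{eq:system} has only $K+1$ or fewer of the polynomials in its denominators. The theorem makes no assumption on the $f_a$. They may be reducible or singular, share factors, or be tangent to any order.

\subsection{Proof Idea}

By the Jacobian criterion, products $T_1,\dots,T_K$ are algebraically dependent exactly when $\dlog T_1\wedge\dots\wedge\dlog T_K=0$. Since $\dlog$ turns products into sums, this form equals $\sum_Ic_I\omega_I$ for integers $c_I$ that can be read from the circuit. Theorem~\ref{thm:structure-intro} thus reduces algebraic dependence to a small system of linear equations. With this test available, we fix the variables one by one and check each time that the algebraic rank has not dropped. At most $k$ variables survive, and what remains is tested on a grid.

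To prove Theorem~\ref{thm:structure-intro}, let $U_J$ be the set of points of $(\C^*)^n$ at which $f_J\neq0$. The de Rham complexes of all the $U_J$ fit into one complex, indexed by the faces of the cube $[0,1]^N$, which computes the cohomology of $U_{[N]}$. A relation $\sum_Ic_I\omega_I=0$ gives a cycle of degree $K$ in this complex, and this cycle is a boundary. We want it to be a boundary in the subcomplex that uses at most $K+1$ coordinates of the cube at a time.

The obstruction comes from the sets $I$ with $|I|\ge K+2$. It lies in the cohomology of degree $K-1+|I|$ with supports in the common zero set of the $f_a$, $a\in I$. For polynomials in general position these groups vanish. They need not vanish when many hypersurfaces pass through the same subvariety, as happens in a Sylvester-Gallai configuration. However, their weights are always at least $K-1+|I|\ge 2K+1$, whereas our cycle has weight at most $2K$. Hence they cannot obstruct it.

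This gives a solution of \eqref{eq:system} with no control on degrees. To bound the orders of the poles we pass to a subcomplex defined by Saito's Hodge filtration. We do so after a monomial change of coordinates, chosen so that the same bound confines the numerators to the Newton polytopes.

\subsection{On the relation to \cite{PS20} and to other work}

The proof in \cite{PS20} first classifies the ways in which a product of quadratics can vanish on the common zeros of two others. It then combines the cases using Sylvester-Gallai arguments. Peleg and Shpilka point out that such a classification looks difficult for more gates or higher degree, and suggest that a different method may be needed. Theorem~\ref{thm:structure-intro} takes the place of the classification in our proof. We never determine how the hypersurfaces meet, because the weight estimate holds for all intersections alike. Accordingly, we neither use nor prove a rank bound.

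Several ingredients come from earlier work. Maps that preserve algebraic rank were introduced to PIT in \cite{BMS13}. Agrawal, Saha, Saptharishi and Saxena \cite{ASSS16} applied them to the multiplication gates, expanding the Jacobian over tuples of factors. This expansion, and logarithmic derivatives, are also central in \cite{DDS21}. When the $f_a$ are linear, the relations among the $\omega_I$ are described by the theorem of Orlik and Solomon \cite{OS80}, and are generated by relations among at most $K+1$ polynomials. That statement fails in higher degree: \eqref{eq:long} gives a relation with $K=2$, although any $2\delta$ of its factors are algebraically independent. The forms $w_{J,A}$ of degree larger than $K$ are what restores a bound of $K+1$.

Ruppert \cite{Rup86} and Gao \cite{Gao03} detect the factors of a polynomial by solving linear equations for closed $1$-forms. Bounds on the order of the poles needed to represent cohomology classes were proved by Deligne and Dimca \cite{DD90}. The monomial coordinates that we use are modeled on those of Cox \cite{Cox95}. The Hodge theory is due to Deligne and Saito, and we only quote it.

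\subsection{Organization}

Section~\ref{sec:prelim} collects the facts we need on algebraic rank, Newton polytopes and Hodge theory. Theorem~\ref{thm:structure-intro} is proved in Section~\ref{sec:structure}. In Section~\ref{sec:pit} we derive Theorems~\ref{thm:main} and~\ref{thm:general} from a test for algebraic independence, which is constructed in Section~\ref{sec:test}. Section~\ref{sec:conclusions} describes what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $\vx^u=x_1^{u_1}\cdots x_n^{u_n}$, and we abbreviate $J\cup\{a\}$ to $J\cup a$. The ring of Laurent polynomials is $\C[\vx^{\pm1}]$. The differential of a complex raises degree by one. A \emph{quasi-isomorphism} is a map of complexes that is bijective on cohomology. We assume throughout that $n\ge1$ and $s\geq 2$. Note that for a list of products of size $s$, each of the following is at most $s$: the number of variables that occur, the number of factors, the total number of monomials, and the sum of the degrees of all factors.

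\subsection{Algebraic Rank}

The \emph{algebraic rank} of a set of polynomials is the transcendence degree over $\F$ of the field that they generate.

\begin{fact}[Jacobian criterion, see \cite{BMS13}]\label{fact:jacobian}
In characteristic zero, polynomials $T_1,\dots,T_K$ are algebraically independent if and only if $dT_1\wedge\dots\wedge dT_K\neq0$. Equivalently, some $K\times K$ minor of the matrix $(\partial T_i/\partial x_j)$ is nonzero.
\end{fact}

\begin{claim}[\cite{BMS13}]\label{cla:faithful}
If an assignment to some of the variables preserves the algebraic rank of $T_1,\dots,T_m$, then it is injective on $\F[T_1,\dots,T_m]$.
\end{claim}

\begin{proof}
The kernel is a prime ideal of a finitely generated domain. The quotient by a nonzero prime ideal would have smaller transcendence degree.
\end{proof}

\subsection{Newton Polytopes}

The \emph{Newton polytope} $P(f)\subset\R^n$ of a nonzero polynomial $f$ is the convex hull of the exponent vectors of its monomials. It satisfies $P(fg)=P(f)+P(g)$, where $+$ is the Minkowski sum.

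\begin{definition}\label{def:Lambda}
For nonzero polynomials $f_1,\dots,f_N$, let $\Lambda_t$ be the maximum of
\[
\big|\,\pi_S\big(P(f_{a_1})+\dots+P(f_{a_j})\big)\cap\Z^S\,\big|
\]
over all $j\le t$, all $a_1,\dots,a_j\in[N]$ (not necessarily distinct), and all $S\subseteq[n]$. Here $\pi_S$ is the projection to the coordinates in $S$.
\end{definition}

Suppose that we assign a value to a variable and that no $f_a$ becomes zero. Each new Newton polytope lies in a coordinate projection of the old one, so $\Lambda_t$ does not increase.

\begin{claim}\label{cla:enumerate}
If the $f_a$ have total size $s$, then the integer points of a sum $P$ of at most $t$ of their Newton polytopes can be listed in time $(st\Lambda_t)^{O(1)}$.
\end{claim}

\begin{proof}
We list the integer points of $\pi_{[j]}(P)$ for $j=1,\dots,n$ in turn. Each is obtained from a point of the previous list by appending a number from $\{0,\dots,st\}$. Membership in $\pi_{[j]}(P)$ is the feasibility of a rational linear program of size $(st)^{O(1)}$, and every list has at most $\Lambda_t$ points.
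\end{proof}

\begin{claim}\label{cla:dense}
If every $f_a$ has a dense encoding of length at most $s$, then $\Lambda_t\le s^t$.
\end{claim}

\begin{proof}
For $X\subseteq[n]$ let $\Delta_X$ be the convex hull of $0$ and the unit vectors indexed by $X$. If $f_a$ is encoded with the variables $X_a$ and the degree bound $\delta_a$, then $P(f_a)\subseteq\delta_a\Delta_{X_a}$, and this simplex has at most $s$ integer points. A sum of such simplices contains all its coordinate projections. So it is enough to show that every integer point of such a sum is a sum of integer points of the summands.

Write the sum as $\Delta_{Y_1}+\dots+\Delta_{Y_q}$, repeating $X_a$ exactly $\delta_a$ times. A point $u$ lies in it if and only if there are numbers $z_{l,i}\ge0$, for $l\in[q]$ and $i\in Y_l$, with $\sum_i z_{l,i}\le1$ for all $l$ and $\sum_l z_{l,i}=u_i$ for all $i$. The matrix of these constraints is the incidence matrix of a bipartite graph, which is totally unimodular. Hence for integral $u$ the $z_{l,i}$ can be chosen integral, and then $u$ is a sum of one vertex from each $\Delta_{Y_l}$.
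\end{proof}

\subsection{Weights}

We work over $\C$ for the rest of this section. For a smooth affine variety $U$, the complex of regular differential forms on $U$ computes $H^*(U,\C)$ \cite{Gro66}. A \emph{logarithmic form} will mean a linear combination of forms $\dlog u_1\wedge\dots\wedge\dlog u_q$, where the $u_i$ are invertible regular functions on $U$. Such a form is closed, and has logarithmic poles on any normal crossings compactification of $U$.

\begin{theorem}[{\cite[3.2.13 and 3.2.14]{Del71}}]\label{thm:deligne}
A logarithmic form on a smooth affine variety that is exact is zero.
\end{theorem}

Of a mixed Hodge structure $H$ we use only its finite increasing weight filtration $W_\bullet H$. We say that $H$ has \emph{weights $\le w$} if $W_wH=H$, and \emph{weights $\ge w$} if $W_{w-1}H=0$. Every morphism $\psi:H\to H'$ of mixed Hodge structures is \emph{strict}, which means that $\psi(W_wH)=\psi(H)\cap W_wH'$ \cite[2.3.5]{Del71}. In particular, if $H'\to H\to H''$ is exact and the outer terms have weights $\ge w$, then so does $H$.

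Let $R$ be the coordinate ring of a smooth irreducible affine variety $Y$. By a \emph{complex of localizations} we mean a bounded complex $\cM$ with two properties. Its terms are finite direct sums of modules $R[1/g]$ with $g\ne0$. The entries of its differential are integer multiples of the inclusions $R[1/g]\subseteq R[1/g']$, where $g$ divides $g'$. Morphisms between such complexes are required to have entries of the same kind. We write $\Omega(\cM)$ for the total complex obtained by replacing each $R[1/g]$ with the complex of regular forms on $\{g\ne0\}$.

\begin{theorem}[\cite{Del71,Sai90}]\label{thm:weights}
The spaces $H^q(\Omega(\cM))$ carry mixed Hodge structures with the following properties.
\begin{enumerate}
\item Morphisms of complexes of localizations induce morphisms of mixed Hodge structures. If some of the summands of $\cM$ form a subcomplex $\cM'$, then the long exact sequence of $\cM'$, $\cM$ and $\cM/\cM'$ consists of such morphisms.
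\item If $\cM$ is a single module $R[1/g]$ in degree $0$, then $H^q(\Omega(\cM))$ has weights $\le 2q$.
\item If $\cM$ is the \v{C}ech complex
\[
R\longrightarrow\bigoplus_a R[1/g_a]\longrightarrow\bigoplus_{a<b}R[1/g_ag_b]\longrightarrow\cdots\longrightarrow R[1/g_1\cdots g_t],
\]
with $R$ in degree $0$, then $H^q(\Omega(\cM))$ has weights $\ge q$.
\end{enumerate}
\end{theorem}

We indicate how to read this from the sources. The module $R[1/g]$ underlies the mixed Hodge module $j_*\Q^H[\dim Y]$, where $j$ is the inclusion of $\{g\neq0\}$, and the inclusions between these modules are morphisms. So $\cM$ underlies a complex of mixed Hodge modules, and its direct image to a point gives the first item \cite[Section~4]{Sai90}. The second item is Deligne's bound for a smooth variety \cite[3.2.15]{Del71}; the two constructions of the mixed Hodge structure agree \cite{Sai00}. The complex in the third item represents $i_*i^!\Q^H_Y[\dim Y]$, where $i$ is the inclusion of $V=\{g_1=\dots=g_t=0\}$, and $H^q(\Omega(\cM))$ is the cohomology with supports $H^q_V(Y)$. The bound holds because $Y$ is smooth and neither $i^!$ nor direct image lowers weights \cite[4.5]{Sai90}. No condition on $V$ is needed.

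\subsection{The Hodge Filtration}

Let $\vy=(y_1,\dots,y_\ell)$, and let $\Omega^p$ be the module of polynomial $p$-forms in $\vy$. For a nonconstant $g\in\C[\vy]$, Saito's theory gives the ring $\C[\vy][1/g]$ a \emph{Hodge filtration} $F_0(g)\subseteq F_1(g)\subseteq\cdots$. It is an exhaustive filtration by finitely generated $\C[\vy]$-modules, and partial derivatives map $F_p(g)$ to $F_{p+1}(g)$. Therefore
\[
\cH(g):\qquad F_0(g)\longrightarrow F_1(g)\,\Omega^1\longrightarrow F_2(g)\,\Omega^2\longrightarrow\cdots\longrightarrow F_\ell(g)\,\Omega^\ell
\]
is a subcomplex of the complex $\Omega^\bullet[1/g]$ of regular forms on $\{g\ne0\}$.

\begin{theorem}[\cite{Sai90,Sai93}, see \cite{MP19}]\label{thm:hodge}
\leavevmode
\begin{enumerate}
\item $F_p(g)\subseteq g^{-(p+1)}\,\C[\vy]$.
\item If $g$ divides $g'$, then $\cH(g)\subseteq\cH(g')$.
\item The inclusion $\cH(g)\subseteq\Omega^\bullet[1/g]$ is a quasi-isomorphism.
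\item $\cH(g)$ contains every logarithmic form on $\{g\neq0\}$.
\end{enumerate}
\end{theorem}

The first item is \cite[Proposition~0.9]{Sai93}, and the second holds because morphisms of mixed Hodge modules respect $F$. For the other two, let $\pi$ be a log resolution of the hypersurface $\{g=0\}$ that is an isomorphism over its complement, and let $E$ be the reduced preimage of the hypersurface. Filter $\Omega^\bullet[1/g]$ by the subcomplexes $(F_{p+t}(g)\,\Omega^p)_p$, so that $t=0$ gives $\cH(g)$. Up to a shift, the $t$-th graded piece is quasi-isomorphic to $R\pi_*\Omega^{-t}(\log E)$ \cite[Section~6]{MP19}. It is therefore acyclic for $t\ge1$. As we are on an affine variety, this gives the third item. Finally, $F_0(g)\,\Omega^\ell$ consists of the top forms whose pullback under $\pi$ has at most simple poles along $E$ \cite[Section~10]{MP19}. The product of a logarithmic $p$-form with any $\ell-p$ of the $dy_i$ is such a form. Hence the coefficients of a logarithmic form lie in $F_0(g)$, which gives the fourth item.

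\section{Structure theorem for relations among logarithmic forms}\label{sec:structure}

This section proves Theorem~\ref{thm:structure-intro}. The $c_I$ and the coefficients of the $f_a$ generate a subfield of $\F$ that embeds in $\C$. The equations \eqref{eq:system} amount to a finite linear system over this subfield. Neither its solvability nor the vanishing of $\sum_Ic_I\omega_I$ is affected by extending the field, so we assume that $\F=\C$.

We first restate the theorem in terms of a complex. For $J\subseteq[N]$ let $U_J=\{\vx\in(\C^*)^n: f_J(\vx)\neq0\}$, and let $\Omega_J$ be the complex of regular forms on $U_J$. If $J\subseteq J'$, then $\Omega_J\subseteq\Omega_{J'}$.

\begin{definition}\label{def:complex}
Let $\cC=\bigoplus\Omega_J\,e_{J,A}$, where the sum is over all pairs of disjoint sets $J,A\subseteq[N]$ and the $e_{J,A}$ are formal symbols. For a $p$-form $\eta\in\Omega_J$, the element $\eta\,e_{J,A}$ has degree $p-|A|$, and
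\[
D(\eta\,e_{J,A})=(-1)^{|A|}\,d\eta\;e_{J,A}+\sum_{a\in A}\varepsilon(a,A)\,\eta\,\big(e_{J\cup a,\,A\setminus a}-e_{J,\,A\setminus a}\big).
\]
Let $\cC_{\le M}$ be the sum of the terms with $|J|+|A|\le M$.
\end{definition}

One should think of $e_{J,A}$ as the face of $[0,1]^N$ on which the coordinates in $J$ are $1$, those in $A$ are free, and the others are $0$. The second part of $D$ is the boundary operator of the cube. It squares to zero and anticommutes with the first part, so $D^2=0$. Since $D$ never increases $|J|+|A|$, each $\cC_{\le M}$ is a subcomplex. These subcomplexes and their quotients have the form $\Omega(\cM)$ for complexes of localizations of $\C[\vx^{\pm1}]$, so Theorem~\ref{thm:weights} applies to them.

Set
\[
z=\sum_{|I|=K}c_I\,\omega_I\,e_{I,\emptyset}\in\cC_{\le K+1}.
\]
It has degree $K$, and $Dz=0$ because the $\omega_I$ are closed. For $w=\sum w_{J,A}\,e_{J,A}$ in $\cC_{\le K+1}$, the left side of \eqref{eq:system} is the coefficient of $e_{J,A}$ in $Dw$. So Theorem~\ref{thm:structure-intro} takes the following form.

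\begin{theorem}\label{thm:structure}
We have $\sum_Ic_I\omega_I=0$ if and only if $z=Dw$ for some $w=\sum w_{J,A}\,e_{J,A}\in\cC_{\le K+1}$ of degree $K-1$ in which every $w_{J,A}$ is $J$-bounded.
\end{theorem}

\begin{example}
Let $K=1$, $f_1=gh$, $f_2=g$ and $f_3=h$, and consider the relation $\dlog f_1-\dlog f_2-\dlog f_3=0$. Then $z=Dw$ for
\[
w=\dlog g\,\big(e_{\{2\},\{1\}}-e_{\{1\},\{2\}}\big)+\dlog h\,\big(e_{\{3\},\{1\}}-e_{\{1\},\{3\}}\big).
\]
Here the certificate records the common factors of pairs of polynomials.
\end{example}

We first find $w$ without the boundedness condition, and then show how to make it bounded.

\subsection{Reducing to $K+1$ polynomials at a time}

Define $\sigma:\cC\to\Omega_{[N]}$ by $\sigma(\eta\,e_{J,\emptyset})=\eta$, and $\sigma(\eta\,e_{J,A})=0$ for $A\neq\emptyset$. This is a map of complexes: when $|A|=1$, the two terms $\eta\,e_{J\cup a,\emptyset}$ and $-\eta\,e_{J,\emptyset}$ cancel under $\sigma$. Note that $\sigma(z)=\sum_Ic_I\omega_I$.

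\begin{claim}\label{cla:sigma}
The map $\sigma$ is a quasi-isomorphism.
\end{claim}

\begin{proof}
The terms with $|J|\ge t$ form a subcomplex for each $t$. The associated graded complex is a direct sum over $J$. The summand for $J$ is the tensor product of $\Omega_J$ with the complex that has the basis $\{e_{J,A}:A\subseteq[N]\setminus J\}$ and the differential
\[
e_{J,A}\longmapsto-\sum_{a\in A}\varepsilon(a,A)\,e_{J,A\setminus a}.
\]
If $J\neq[N]$, this is the augmented chain complex of a nonempty simplex, which is acyclic. Hence the inclusion of the remaining term $\Omega_{[N]}\,e_{[N],\emptyset}$ in $\cC$ is a quasi-isomorphism. Its composition with $\sigma$ is the identity.
\end{proof}

\begin{claim}\label{cla:high-weight}
For all $q$ and $M\geq 0$, the space $H^q(\cC/\cC_{\le M})$ has weights $\ge q+M+1$.
\end{claim}

\begin{proof}
For $t\ge1$, the quotient $\cC_{\le t}/\cC_{\le t-1}$ is a direct sum over the sets $I=J\cup A$ of size $t$. In it the terms $e_{J,A\setminus a}$ of the differential vanish. The summand for $I$ therefore comes from the complex of localizations that has $\C[\vx^{\pm1}][1/f_J]$ in degree $|J|-t$ for every $J\subseteq I$, and whose differential adds one element to $J$. Up to the signs of the basis elements, this is the \v{C}ech complex of $(f_a)_{a\in I}$, shifted down by $t$. By Theorem~\ref{thm:weights}(3), $H^q(\cC_{\le t}/\cC_{\le t-1})$ has weights $\ge q+t$.

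For $t>M$ we have the exact sequence of mixed Hodge structures
\[
H^q(\cC_{\le t-1}/\cC_{\le M})\longrightarrow H^q(\cC_{\le t}/\cC_{\le M})\longrightarrow H^q(\cC_{\le t}/\cC_{\le t-1}).
\]
By induction on $t$, the middle term has weights $\ge q+M+1$. For $t\ge N$ we have $\cC_{\le t}=\cC$.
\end{proof}

\begin{claim}\label{cla:exact}
If $\sum_Ic_I\omega_I=0$, then $z$ is a boundary in $\cC_{\le K+1}$.
\end{claim}

\begin{proof}
Consider the exact sequence of mixed Hodge structures
\[
H^{K-1}(\cC/\cC_{\le K+1})\xrightarrow{\ \partial\ }H^K(\cC_{\le K+1})\longrightarrow H^K(\cC).
\]
Since $\sigma(z)=0$, Claim~\ref{cla:sigma} shows that the class $[z]$ maps to zero in $H^K(\cC)$. Thus $[z]$ is in the image of $\partial$.

For $|I|=K$, the inclusion of $\Omega_I\,e_{I,\emptyset}$ in $\cC_{\le K+1}$ comes from a morphism of complexes of localizations. The class $[z]$ is a sum of images of classes in the spaces $H^K(\Omega_I)$, and these have weights $\le2K$ by Theorem~\ref{thm:weights}(2). Hence $[z]\in W_{2K}H^K(\cC_{\le K+1})$. By strictness,
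\[
[z]\in\partial\big(W_{2K}H^{K-1}(\cC/\cC_{\le K+1})\big).
\]
By Claim~\ref{cla:high-weight}, with $q=K-1$ and $M=K+1$, the space $H^{K-1}(\cC/\cC_{\le K+1})$ has weights $\ge2K+1$. Therefore $[z]=0$.
\end{proof}

\subsection{Bounding the poles and the numerators}

We introduce one new variable for each inequality that is needed to describe the polytopes $P_J$. Choose vectors $v_1,\dots,v_\ell\in\Z^n$ that span $\R^n$, such that for every $J\subseteq[N]$
\begin{equation}\label{eq:facets}
P_J=\{u\in\R^n:\langle v_i,u\rangle\ge h_{J,i}\text{ for all }i\in[\ell]\},\qquad\text{where } h_{J,i}=\min_{u\in P_J}\langle v_i,u\rangle .
\end{equation}
This is possible because the $P_J$ are finitely many lattice polytopes. The vectors $h_J=(h_{J,i})_i$ are integral, and $h_J=\sum_{a\in J}h_{\{a\}}$. The number $\ell$ may be very large, but it plays no role in the algorithm.

Let $L=2K+2$, and define an injective linear map and an injective ring homomorphism by
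\[
\varphi:\Z^n\to\Z^\ell,\quad \varphi(u)=\big(L\langle v_i,u\rangle\big)_{i\in[\ell]},\qquad\qquad
\mu:\C[\vx^{\pm1}]\to\C[\vy^{\pm1}],\quad\mu(\vx^u)=\vy^{\varphi(u)}.
\]
By the definition of $h_J$, the Laurent polynomial $\vy^{-Lh_J}\mu(f_J)$ is a polynomial. It is the product of the corresponding polynomials for the elements of $J$. Put
\[
g_J=y_1\cdots y_\ell\cdot\vy^{-Lh_J}\mu(f_J)\in\C[\vy],
\]
so that $g_J$ divides $g_{J'}$ whenever $J\subseteq J'$. Let $\widetilde\Omega_J$ be the complex of regular forms on $\{g_J\ne0\}$. Using the bases $\dlog x_i$ and $\dlog y_i$, we can write
\[
\Omega_J=\C[\vx^{\pm1}][1/f_J]\otimes\textstyle\bigwedge\C^n,\qquad
\widetilde\Omega_J=\C[\vy^{\pm1}][1/\mu(f_J)]\otimes\bigwedge\C^\ell .
\]
Pullback of forms is the map of complexes $\mu\otimes\bigwedge\varphi:\Omega_J\to\widetilde\Omega_J$, which we also denote by $\mu$.

We need a map in the other direction. Let $\tau:\C[\vy^{\pm1}]\to\C[\vx^{\pm1}]$ be the linear map that sends $\vy^{\varphi(u)}$ to $\vx^u$ and all other monomials to $0$. It satisfies $\tau(\mu(f)G)=f\,\tau(G)$, so it extends to the localizations by $\tau(G/\mu(f_J)^j)=\tau(G)/f_J^j$. Fix a linear map $\lambda:\C^\ell\to\C^n$ with $\lambda\circ\varphi=\mathrm{id}$, and let
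\[
\rho=\tau\otimes\textstyle\bigwedge\lambda:\ \widetilde\Omega_J\longrightarrow\Omega_J .
\]
Then $\rho\circ\mu=\mathrm{id}$, and both maps are compatible with the inclusions for $J\subseteq J'$.

\begin{claim}\label{cla:rho}
The map $\rho$ commutes with $d$.
\end{claim}

\begin{proof}
If $\theta$ is a wedge product of forms $\dlog y_i$, then $\theta$ and $\rho(\theta)$ are closed, and $\rho(\eta\wedge\theta)=\rho(\eta)\wedge\rho(\theta)$ for all $\eta$. So it is enough to check the claim on a function $G=\vy^b\mu(f)$, where $b\in\Z^\ell$ and $f=f_J^{-j}$. If $b=\varphi(u)$, then $G=\mu(\vx^uf)$, and both $\rho(dG)$ and $d\rho(G)$ equal $d(\vx^uf)$. Otherwise $\rho(G)=0$. In this case every coefficient of
\[
dG=\vy^b\Big(\mu(f)\sum_i b_i\dlog y_i+\mu(df)\Big)
\]
is $\vy^b$ times a function in the image of $\mu$, so $\rho(dG)=0$ as well.
\end{proof}

\begin{claim}\label{cla:bounded}
If $\eta\in\cH(g_J)$ is a $p$-form and $p\le 2K$, then $\rho(\eta)$ is $J$-bounded.
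\end{claim}

\begin{proof}
Write $\eta$ in terms of the wedge products of the $\dlog y_i$. As $dy_i=y_i\dlog y_i$, Theorem~\ref{thm:hodge}(1) shows that each coefficient has the form
\[
\frac{G}{g_J^{\,p+1}}=\frac{G\cdot(y_1\cdots y_\ell)^{-(p+1)}\cdot\vy^{(p+1)Lh_J}}{\mu(f_J)^{p+1}},\qquad G\in\C[\vy].
\]
Its image under $\tau$ is a combination of functions $\vx^u/f_J^{\,p+1}$, where $\vy^{\varphi(u)}$ occurs in the numerator on the right. For such $u$ and every $i$,
\[
L\langle v_i,u\rangle\ \ge\ (p+1)Lh_{J,i}-(p+1).
\]
Since $p+1<L$ and $\langle v_i,u\rangle$ is an integer, we get $\langle v_i,u\rangle\ge(p+1)h_{J,i}$. By \eqref{eq:facets}, $u\in(p+1)P_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Suppose that $z=Dw$. Then $\sum_Ic_I\omega_I=\sigma(z)=d\,\sigma(w)$ is an exact logarithmic form on $U_{[N]}$, and it is zero by Theorem~\ref{thm:deligne}.

Conversely, suppose that $\sum_Ic_I\omega_I=0$. Consider
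\[
\widetilde\cH=\bigoplus_{|J|+|A|\le K+1}\cH(g_J)\,e_{J,A}\quad\subseteq\quad\widetilde\cC=\bigoplus_{|J|+|A|\le K+1}\widetilde\Omega_J\,e_{J,A},
\]
with the differential given by the formula in Definition~\ref{def:complex}. By Theorem~\ref{thm:hodge}(2), $\widetilde\cH$ is a subcomplex. Filter both complexes by $|A|$. On the graded pieces the inclusion is a direct sum of shifts of the inclusions $\cH(g_J)\subseteq\widetilde\Omega_J$. By Theorem~\ref{thm:hodge}(3), the inclusion $\widetilde\cH\subseteq\widetilde\cC$ is thus a quasi-isomorphism.

Applying $\mu$ and $\rho$ to each summand gives maps of complexes $\mu:\cC_{\le K+1}\to\widetilde\cC$ and $\rho:\widetilde\cC\to\cC_{\le K+1}$, the latter by Claim~\ref{cla:rho}. By Claim~\ref{cla:exact}, $\mu(z)$ is a boundary in $\widetilde\cC$. Its components are logarithmic forms, so it lies in $\widetilde\cH$ by Theorem~\ref{thm:hodge}(4). Hence $\mu(z)=D\widetilde w$ for some $\widetilde w\in\widetilde\cH$ of degree $K-1$.

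Let $w=\rho(\widetilde w)$. Then $Dw=\rho(\mu(z))=z$. The coefficient of $e_{J,A}$ in $\widetilde w$ is a form in $\cH(g_J)$ of degree $K-1+|A|\le2K$. By Claim~\ref{cla:bounded}, $w_{J,A}$ is $J$-bounded.
\end{proof}

\section{Identity testing for depth-4 circuits}\label{sec:pit}

We deduce the two algorithmic theorems from the following test, whose proof is in Section~\ref{sec:test}.

\begin{theorem}\label{thm:test}
Given products $T_1,\dots,T_K$ of nonzero polynomials, of size $s$, one can decide deterministically in time $\big(s^{K^2}\Lambda_{K(K+1)}\big)^{O(1)}$ whether they are algebraically independent.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
A product with a zero factor is zero under every assignment, so we discard it. We go over the remaining products and keep each one that is algebraically independent of those already kept, stopping if $k$ have been kept. After renumbering, this gives a transcendence basis $T_1,\dots,T_r$ with $r\le k$.

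Next we process $x_1,\dots,x_n$ in order. At $x_j$ we look for $\alpha\in\{0,\dots,2s\}$ such that, after setting $x_j=\alpha$, no factor is zero and $T_1,\dots,T_r$ are still algebraically independent. If there is such an $\alpha$, we make the assignment and continue with the resulting polynomials. If there is none, we leave $x_j$ free. Assignments increase neither the size nor $\Lambda_{k(k+1)}$. We thus make $O(s^2)$ calls to Theorem~\ref{thm:test}, all with $K\le k$, and the running time is as stated.

\begin{claim}\label{cla:free}
At most $r$ variables are left free.
\end{claim}

\begin{proof}
Suppose that $x_j$ was left free, and consider the Jacobian matrix of $T_1,\dots,T_r$ at that moment. Assume that it has a nonzero $r\times r$ minor that avoids the column of $x_j$. (For $r=0$ the empty minor is $1$.) The product of this minor with all the factors is a nonzero polynomial of degree at most $2s$. It therefore stays nonzero at $x_j=\alpha$ for some $\alpha\in\{0,\dots,2s\}$. The minor involves no derivative with respect to $x_j$, so its value at $x_j=\alpha$ is a minor of the Jacobian matrix after the assignment. By Fact~\ref{fact:jacobian} we would have accepted $\alpha$, a contradiction.

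So all $r\times r$ minors that avoid the column of $x_j$ were zero. They are still zero at the end, because the minors of each later Jacobian matrix are specializations of earlier ones. The final Jacobian matrix has a nonzero $r\times r$ minor, and this minor must use the column of every free variable.
\end{proof}

The assignment preserves the algebraic rank of $T_1,\dots,T_m$. By Claim~\ref{cla:faithful} it sends no nonzero polynomial $C(T_1,\dots,T_m)$ to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
When written as sums of monomials, the factors have size $s'=s^{O(1)}$. By Claim~\ref{cla:dense}, $\Lambda_{k(k+1)}\le s^{k(k+1)}$. The $k$ gates have algebraic rank at most $k$, so Theorem~\ref{thm:general} applies and takes time $s^{O(k^2)}$. It turns $\Phi$ into a polynomial of degree at most $s'$ in at most $k$ variables, which is zero if and only if $\Phi$ is. We decide this by evaluating the circuit on a grid with $s'+1$ values for each free variable.

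A $\SPSP$ circuit has at most $kd$ factors, each with at most $\binom{n+\delta}{\delta}$ coefficients. This gives the second bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:test}}\label{sec:test}

Let $f_1,\dots,f_N$ be the list of all occurrences of factors, so that $N\le s$. Let $E$ be the $K\times N$ matrix with $E_{i,a}=1$ if the $a$-th occurrence belongs to $T_i$, and $E_{i,a}=0$ otherwise. Then $\dlog T_i=\sum_aE_{i,a}\dlog f_a$, and hence
\[
\frac{dT_1\wedge\dots\wedge dT_K}{T_1\cdots T_K}=\sum_{|I|=K}c_I\,\omega_I,
\]
where $c_I$ is the minor of $E$ with columns $I$. By Fact~\ref{fact:jacobian} and Theorem~\ref{thm:structure-intro}, the $T_i$ are algebraically dependent if and only if \eqref{eq:system} has a solution in which each $w_{J,A}$ is $J$-bounded. We show that this is a linear system of the required size. Write $\Lambda=\Lambda_{K(K+1)}$.

\paragraph{The unknowns:}
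There are at most $(2N+1)^{K+1}$ pairs $(J,A)$. For each of them, the unknowns are the coefficients of $w_{J,A}$ with respect to the forms \eqref{eq:bounded}, where $p=K-1+|A|\le2K$. There are at most $n^{2K}$ choices for $B$. The exponent $u$ ranges over the integer points of $(K+|A|)P_J$. This polytope is a Minkowski sum of Newton polytopes of factors, and the number of summands is
\[
|J|\,(K+|A|)\ \le\ |J|\,(2K+1-|J|)\ \le\ K(K+1).
\]
It therefore has at most $\Lambda$ integer points, which we list using Claim~\ref{cla:enumerate}. In total there are $s^{O(K)}\Lambda$ unknowns.

\paragraph{The equations:}
For an integer $e$ we have
\[
d\Big(\frac{\vx^u}{f_J^{\,e}}\,\theta_B\Big)=\frac{\vx^u}{f_J^{\,e+1}}\sum_{i=1}^n\Big(u_if_J-e\,x_i\frac{\partial f_J}{\partial x_i}\Big)\dlog x_i\wedge\theta_B .
\]
Hence, when equation \eqref{eq:system} for the pair $(J,A)$ is written in the basis $\theta_B$, all its denominators divide $f_J^{\,K+|A|+1}$. We multiply the equation by this polynomial, which is a product of $O(K^2)$ of the $f_a$. After that, the right side and the form that multiplies any one unknown are each a sum of $s^{O(1)}$ terms, for the unknowns, or $s^{O(K)}$ terms, for the right side. Each term is a scalar multiple of some $\vx^u\theta_B$ times a product of $O(K^2)$ polynomials from among the $f_a$ and the $x_i\,\partial f_a/\partial x_i$. All of these can be expanded into monomials in time $s^{O(K^2)}$.

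Each unknown occurs in at most $2K+3$ of the equations \eqref{eq:system}. Comparing coefficients therefore gives a linear system over $\F$ with $s^{O(K^2)}\Lambda$ nonzero entries. We decide whether it is solvable by Gaussian elimination, and declare the $T_i$ independent exactly when it is not. This proves Theorem~\ref{thm:test}. \qed

\medskip
Over $\Q$, the entries of the system are polynomials of degree $O(K^2)$ in the coefficients of the $f_a$, with integer coefficients of polynomial bit length. The assignments of Section~\ref{sec:pit} use integers of size at most $2s$. So all the numbers have polynomial bit length, and the bounds on bit complexity stated in the introduction follow.

\section{Conclusions and future research}\label{sec:conclusions}

We showed that, for fixed top fan-in, testing a depth-$4$ circuit costs only polynomially more than writing its bottom polynomials densely. This does not settle PIT for depth-$4$ circuits of bounded top fan-in, and three gaps remain.

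The first is sparsity. Theorem~\ref{thm:general} applies to every circuit, but $\Lambda_t$ can be exponential in the size, as it is for the single factor $x_1^n+\dots+x_n^n$. Theorem~\ref{thm:structure-intro} does confine the difficulty to forms with poles along boundedly many factors.

\begin{problem}
Suppose that each $f_a$ has at most $s$ monomials and degree at most $s$, that $n,N\le s$, and that $K$ is fixed. If \eqref{eq:system} is solvable, does it have a solution with $s^{O(1)}$ monomials? Can a set of this size that contains them be found efficiently?
\end{problem}

Positive answers would give, by the argument of Sections~\ref{sec:pit} and~\ref{sec:test}, a polynomial time algorithm for all depth-$4$ circuits of bounded top fan-in in characteristic zero.

The second gap is that our algorithm reads the factors, while the algorithms based on rank bounds only evaluate the circuit.

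\begin{problem}
For fixed $k$, is there an explicit hitting set for $\SPSP$ circuits of size polynomial in $d$ and $\binom{n+\delta}{\delta}$, with an exponent independent of $\delta$?
\end{problem}

Such a set would be optimal up to a polynomial, since even the polynomials of degree at most $\delta$ require $\binom{n+\delta}{\delta}$ points.

The third gap is the characteristic. We used characteristic zero both in the Jacobian criterion and in the proof of Theorem~\ref{thm:structure-intro}, and we do not know whether Theorem~\ref{thm:main} holds over finite fields.

\end{document}
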